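\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Holomorphic Chern--Simons Theory with Exceptional Gauge Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

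\begin{abstract}
We determine the anomalies of holomorphic Chern--Simons theory coupled to Kodaira--Spencer gravity in complex dimension three. If a Green--Schwarz term cancels the one-loop anomaly, then all higher anomalies vanish. This happens exactly for $\mathfrak{sl}_2$, $\mathfrak{sl}_3$, $\mathfrak{so}_8$ and the five exceptional Lie algebras. For these we solve the quantum master equation on compact Calabi--Yau threefolds, under one condition on Chern characters, and obtain holomorphic analogs of the perturbative Chern--Simons invariants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The perturbative invariants of Chern--Simons theory \cite{AS,Ko} rest on two facts: the graph integrals converge, and the boundary terms in Stokes' theorem cancel. The complex counterpart is holomorphic Chern--Simons theory on a Calabi--Yau threefold \cite{Wit}. There, convergence was proved by M.~Wang \cite{W} on $\C^d$ and by Wang and Yan \cite{WY1,WY2} on closed real-analytic K\"ahler manifolds. The remaining obstacle is the boundary terms, called anomalies. Wang showed that they are indexed by Laman graphs, and these occur at every loop order.

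The one-loop anomaly is nonzero for every semisimple gauge algebra $\g$. Costello and Li \cite{CL1,CL2} found that it may be cancelled by letting the complex structure fluctuate according to Kodaira--Spencer gravity \cite{BCOV}. In the type I version, the fields are a $\g$-valued Dolbeault form $A$ and a divergence-free vector-valued Dolbeault form $\mu$. On $\C^3$ we take the interaction
\begin{equation}\label{action}
I=\int\Omega\wedge\left[\frac{\Omega(\mu,\mu,\mu)}{6\lambda^2}+\frac1\lambda\left(\frac16\langle A,[A,A]\rangle+\frac12\langle A,\mu^j\partial_jA\rangle+\frac\kappa6\tr J^3\right)\right].
\end{equation}
Here $\lambda$ is the formal string coupling, $\langle\,,\rangle$ is a nondegenerate invariant form on $\g$, $\kappa$ is a constant, and $J^i_j=\partial_j\mu^i$.

For which $\g$ does this theory exist to all orders? Costello and Li \cite{CL2} obtained a quantization on $\C^3$ for $\g=\mathfrak{so}_8$. Their method uses stable Lie algebra cohomology in a large $N$ family of gauge algebras, so it does not reach the exceptional ones. Those are known to admit a one-loop cancellation in related BF theories, by work of Costello \cite{C2} and of Bittleston, Sharma and Skinner \cite{BSS}. S.~Li and Wang \cite{LW} have announced a quantization of the full closed-string theory, without gauge fields, on compact Calabi--Yau manifolds. Our first result answers the question.

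\begin{theorem}[See Corollary \ref{list}, Theorem \ref{allorders}]\label{A}
Let $\g$ be semisimple and consider \eqref{action} on $\C^3$.
\begin{enumerate}
\item If the anomaly of order $\lambda^0$ vanishes, then the quantum master equation holds to all orders, with no further counterterm.
\item One can choose $\langle\,,\rangle$ and $\kappa$ so that this happens if and only if $\g$ is one of
\[
\mathfrak{sl}_2,\quad\mathfrak{sl}_3,\quad\mathfrak{so}_8,\quad\g_2,\quad\mathfrak f_4,\quad\mathfrak e_6,\quad\mathfrak e_7,\quad\mathfrak e_8 .
\]
The choice is unique up to a common sign.
\end{enumerate}
\end{theorem}

The quantizations of \cite{CL1} extend to certain Calabi--Yau manifolds with a scaling symmetry. Our second result treats compact threefolds. As far as we know, it is new for $\mathfrak{so}_8$ as well.

\begin{theorem}[See Theorem \ref{curved}]\label{B}
Let $\g$ be on this list. Let $X$ be a compact K\"ahler threefold with a holomorphic volume form $\Omega$, and let $\cG$ be a holomorphic principal bundle whose structure group has Lie algebra $\g$. Assume
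\begin{equation}\label{tadpole}
\ch_2(\ad\cG)=\frac{\dim\g+2}{10}\,\ch_2(T_X)\quad\text{in }H^4(X,\C).
\end{equation}
Choose a Ricci-flat K\"ahler metric and a Hermitian structure on $\cG$. Then the graph integrals of an explicit covariant form of \eqref{action} converge and satisfy the quantum master equation to all orders.
\end{theorem}

Finally, we obtain invariants.

\begin{theorem}[See Theorem \ref{invariance}]\label{C}
Assume also that $H^*(X,\ad\cG)=0$, and let $\sum_k\lambda^kF_k$ be the sum of connected vacuum graph integrals. For $k\ge1$, the number $F_k$ depends only on $(X,\Omega,\cG)$.
\end{theorem}

The proof of Theorem \ref{A} evaluates no integral beyond one loop. In dimension three every anomaly has four legs, and the anomaly of order $\lambda^k$ is divisible by the $(k+1)$-st power of the determinant of three of the momenta. It therefore vanishes on fields of low polynomial degree. The fields on which a cocycle vanishes form a subalgebra, and fields of low degree generate everything.

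For Theorem \ref{B} we show that the anomaly on $X$ is the flat anomaly evaluated in a background field. The background is Kapranov's curvature series \cite{Ka}, written in coordinates of Pleba\'nski's type \cite{Pl}. A substitution of curvature for background fields also appears in \cite{LW}.

We use the constrained formulation of \cite{BCOV}. Gravitational descendants are not included, and the harmonic modes of $\mu$, which vary the complex structure of $X$, are held fixed.

\medskip
\noindent\textbf{Conventions}
\begin{enumerate}
\item $\g$ is a nonzero complex semisimple Lie algebra of dimension $N$. For $a\in\g$, $\tr a^m$ is taken in the adjoint representation.
\item A field of form degree $(0,q)$ has degree $q-1$, and the Koszul sign rule applies. Thus an alternating multidifferential operator defines a functional of the fields.
\item For a quartic polynomial $f$, $\pol f$ is the coefficient of $s_1s_2s_3s_4$ in $f(\sum s_ix_i)$.
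\item A graph $\Gamma$ has vertices $\Gamma_0$, internal edges $\Gamma_1$, and $h$ loops.
\end{enumerate}

\section{Feynman graph integrals of the coupled theory.}

\subsection{Fields and interaction.}

Let $X$ be either $\C^3$, with the flat metric and the trivial bundle, or as in Theorem \ref{B}. We scale the metric so that $\det g_{i\bar j}=1$ in coordinates with $\Omega=d^3z$. For $\alpha\in\Omega^{0,*}(T^*)$, define $\curl\alpha\in\Omega^{0,*}(T)$ by $\iota_{\curl\alpha}\Omega=\partial\alpha$.

\begin{definition}
The \textbf{space of fields} is
\[
\cE=\curl\Omega^{0,*}_c(T^*)\oplus\Omega^{0,*}_c(\ad\cG),
\]
with elements $\phi=(\mu,A)$. The \textbf{BV kernel} is the operator $K=(-\lambda^2\curl)\oplus\lambda\langle\,,\rangle^{-1}$. The Hamiltonian vector field of a functional is $K$ applied to its variational derivative.
\end{definition}

On $\C^3$ we describe constant-coefficient operators by their symbols on plane waves $\phi_i=(v_i,a_i)e^{p_i\cdot z}$. We always take these to be \emph{transverse}, meaning $v_i\cdot p_i=0$. For a functional we also impose $\sum p_i=0$. Put
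\[
J_i=v_i\otimes p_i\in\mathfrak{sl}_3,\qquad B(\phi_i,\phi_j)=\langle a_i,a_j\rangle+\kappa\tr(J_iJ_j).
\]
Let $[\,,]$ be the bracket of the semidirect product of vector fields and $\g$-valued functions. The symbol of \eqref{action} is
\begin{equation}\label{symbol}
I(\phi_1,\phi_2,\phi_3)=\lambda^{-2}\det(v_1,v_2,v_3)+\lambda^{-1}\big(\langle a_1,[\phi_2,\phi_3]_\g\rangle+(v_1\cdot p_2)B(\phi_2,\phi_3)\big).
\end{equation}
On covectors of momentum $p$, $K$ acts by $\alpha\mapsto\lambda^2\alpha\times p$. Hence the Hamiltonian vector field of $I$ is $\frac12[\phi,\phi]_\lambda$, where
\begin{equation}\label{bracket}
[\phi_1,\phi_2]_\lambda=[\phi_1,\phi_2]+\lambda B(\phi_1,\phi_2)\,(p_1\times p_2,\,0).
\end{equation}

\begin{remark}
A translation-invariant holomorphic functional of degree zero is cubic, and three momenta with zero sum have zero determinant. By classical invariant theory, the functionals of this kind that are invariant under $SL_3$ and $\g$ are spanned by the terms of \eqref{action}, taken for each simple factor. So no other invariant counterterm is available. Gravitational corrections like the last term of \eqref{action} occur in dimension five in \cite{CW}.
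\end{remark}

\subsection{Propagator in Schwinger spaces.}

Let $\db^*=-g^{i\bar j}\iota_{\bar j}\nabla_i$ and $\Box=[\db,\db^*]$.

\begin{definition}
The \textbf{propagator} $P_t$ is the integral kernel of $\exp(-t\Box-dt\,\db^*)K$.
\end{definition}

The operator $\db^*$ is compatible with the pairings and commutes with $K$; on compact $X$ this is visible in Lemma \ref{frame}. So $P_t$ is graded symmetric, is closed under $\db+d_t$, and has its $\mu$-component in the image of $\curl$ in each variable. On $\C^3$ it is a constant times
\[
K(y)\,e^{-(z-w)\cdot y}\,d^3y,\qquad y=(\bar z-\bar w)/t .
\]

Given a graph $\Gamma$, put an interaction at each vertex, $P_{t_e}$ on each edge and a field on each leg. Integrating over $X^{\Gamma_0}$ gives a form $w_\Gamma$ on the Schwinger space $(0,L]^{\Gamma_1}$. Set
\[
I[L]=\sum_{\Gamma\text{ connected}}\frac1{|\Aut\Gamma|}\int_{(0,L]^{\Gamma_1}}w_\Gamma .
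\]
On $\C^3$ we omit graphs without legs.

Give $\lambda$ weight $1$, a half-edge of type $\mu$ weight $1$, and a half-edge of type $A$ weight $\frac12$. Every vertex in this paper has positive total weight, except for one univalent vertex of weight zero in Section \ref{CY}. Hence finitely many graphs contribute to a given order in $\lambda$ with a given number of legs.

The heat kernel at time $L$ defines a BV Laplacian $\Delta_L$ and a bracket $\{\,,\}_L$ on functionals on $\cE$. The \textbf{quantum master equation} \cite{C1} is
\begin{equation}\label{QME}
\db I[L]+\tfrac12\{I[L],I[L]\}_L+\Delta_LI[L]=0\qquad\text{on }\cE .
\end{equation}

\subsection{Integrals over boundaries.}

We recall three facts from \cite[\S3]{W}.

First, the iterated real blow-up of $[0,L]^{\Gamma_1}$ along the coordinate subspaces is a compact manifold with corners, the \emph{compactified Schwinger space}. Besides the faces $t_e=L$, it has one face for each nonempty set of edges shrinking to zero. We write $\PP_\Gamma$ for the face where all edges shrink. It has dimension $|\Gamma_1|-1$.

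Second, let $\Gamma$ be connected without self-loops. Choose a root vertex, and let $u$ be the positions of the other vertices relative to it. Let $M(t)$ be the reduced graph Laplacian with weights $1/t_e$, and put $\eta=M(t)\bar u$. The variables $y_e$ of the edges are linear in $\eta$, and
\begin{equation}\label{kirchhoff}
y=C(t)\eta,\qquad\bar u=M(t)^{-1}\eta .
\end{equation}
Here $C(t)\eta$ is the electric current with sources $\eta$ and resistances $t_e$. The matrices $C$ and $M^{-1}$ extend smoothly to the compactified space, and $M^{-1}=0$ on $\PP_\Gamma$.

Third, on $\C^3$ the forms $w_\Gamma$ extend smoothly to the compactified space. This is proved for plane-wave test forms, with polynomial bounds in the momenta, so it covers vertices that carry no leg.

On compact $X$, Lemma \ref{bounded} will show that $w_\Gamma$ is bounded on the compactified space and has a limit on the interior of each face. In both cases we may make the following definition.

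\begin{definition}
For connected $\Gamma$ with at least one edge, let $O_\Gamma$ be the local functional $\int_{\PP_\Gamma}w_\Gamma$. The \textbf{anomaly} is
\[
O=\db I+\sum_\Gamma\frac{O_\Gamma}{|\Aut\Gamma|}=\sum_k\lambda^kO_k .
\]
The graph with two vertices and one edge contributes $\frac12\{I,I\}$.
\end{definition}

\begin{proposition}\label{stokes}
The left side of \eqref{QME} equals $O[L]$, the sum over connected graphs with one vertex labeled $O$ and all others labeled $I$. In particular, \eqref{QME} holds if $O$ vanishes on $\cE$.
\end{proposition}

\begin{proof}
This is the argument of \cite[\S4.1]{W}. Since $P_t$ is closed, $d_tw_\Gamma$ is given by letting $\db$ act on the vertices and the legs. Apply Stokes' theorem. For bounded forms with limits on the open faces, this is justified by dominated convergence.

The faces $t_e=L$ give the bracket and the BV Laplacian. On the face where a connected subgraph $\Gamma'$ shrinks, the other propagators are smooth and act as test forms. This face therefore gives $\Gamma/\Gamma'$ with the vertex $O_{\Gamma'}$. If $\Gamma'$ is disconnected, the limit is pulled back from the product of the spaces $\PP$ of its components. That product has smaller dimension than $\PP_{\Gamma'}$, so the face contributes zero.
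\end{proof}

\section{Anomalies on $\C^3$.}

\subsection{The form of the anomaly.}

The following formula is due to \cite{BGKWY}; see also \cite[\S4.2]{W}. Graphs with self-loops vanish on $\C^3$, since $y=0$ on a self-loop.

\begin{lemma}\label{current}
Let $y$ be the current in $\Gamma$ whose sources are the external momenta. Let $W_\Gamma(y)$ be the contraction of the symbols of the vertices with the $K(y_e)$. Up to a nonzero constant, the symbol of $O_\Gamma$ is
\[
\int_{\PP_\Gamma}W_\Gamma(y)\,d^{3h}y ,
\]
where $d^{3h}y$ is the constant volume form on the affine space of flows with these sources. It vanishes unless $|\Gamma_1|=3h+1$. It also vanishes if $\Gamma$ has a bridge and more than one edge.
\end{lemma}

\begin{proof}
The exponent in the product of the propagators is $-u\cdot\eta$. By the reproducing formula for a Gaussian, integration against $e^{k\cdot u}$ extracts the coefficient of the top power of $d\eta$ and evaluates it at $\eta=k$. On $\PP_\Gamma$ the variables $\bar u$ and $d\bar u$ drop out of the test form, by \eqref{kirchhoff}. What remains of $\prod_ed^3y_e$ is $d^{3h}y$. The first vanishing statement follows from $\dim\PP_\Gamma=|\Gamma_1|-1$. The second holds because the current does not depend on the length of a bridge.
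\end{proof}

A trivalent graph with $3h+1$ edges has $2h+2$ vertices and therefore four legs. Also $\db I=0$. So each $O_k$ is an alternating form in four plane waves. Put
\[
D=\det(p_1,p_2,p_3),\qquad m_{ij}=v_i\cdot p_j .
\]
Note that $D$ is alternating in all four momenta.

\begin{lemma}\label{divisible}
We have $O_k=D^{k+1}R_k$. Each monomial of $R_k$ has exactly one factor for each $i$, which is either a coordinate of $a_i$ or one of the $m_{ij}$. If $k$ is odd, then $O_k$ vanishes on four vector fields.
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ has $n_0$ vertices of type $\Omega(\mu,\mu,\mu)$ and $n_1$ edges of type $\mu$. Its order in $\lambda$ is
\[
k=n_1-n_0+|\Gamma_1|-|\Gamma_0|=n_1-n_0+h-1 .
\]
Let $S\in GL_3$ act on the momenta, and dually on the $v_i$. Each of the $n_0$ vertices is multiplied by $(\det S)^{-1}$. Each of the $n_1$ edges and each loop is multiplied by $\det S$. Everything else is invariant. So $O_k$ is multiplied by $(\det S)^{k+1}$.

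If $D\ne0$, move $p_1,p_2,p_3$ to the standard basis. Then $v_i$ becomes $(m_{i1},m_{i2},m_{i3})$, which gives the first claim.

For $k$ odd, $R_k$ is alternating. On four vector fields it is a linear form on $V_1\otimes\dots\otimes V_4$, where
\[
V_i=\Big\{(m_{ij})_{j\ne i}:\sum_jm_{ij}=0\Big\}.
\]
The character of $S_4$ on this tensor product takes the values $16,0,4,-2,2$ on the classes of $1$, $(12)$, $(12)(34)$, $(123)$, $(1234)$. The sign representation therefore has multiplicity $(16+12-16-12)/24=0$.
\end{proof}

\subsection{The Green--Schwarz cancellation.}

Regard $B=\langle a,a\rangle+\kappa\tr J^2$ as a polynomial on $\g\oplus\mathfrak{sl}_3$, and put
\[
\Pi=\frac1{24}\tr a^4-\frac1{48}\tr a^2\,\tr J^2+\frac{N+2}{960}(\tr J^2)^2 .
\]
The next proposition is a Riemann--Roch computation in the style of \cite{AW}. We include it to fix the relative coefficients.

\begin{proposition}\label{oneloop}
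We have $O_k=0$ for $k<0$, and
\[
O_0=D\cdot\pol\left(\tfrac18B^2+c\,\Pi\right)
\]
for a universal constant $c\ne0$.
\end{proposition}

\begin{proof}
By \eqref{bracket}, a vertex together with one of its edges has order at least $0$ in $\lambda$. Every further edge has order at least $1$. So a graph with $h\ge1$ loops has order at least $h-1$. By Lemma \ref{current}, only the one-edge tree and the square contribute in orders $k\le0$.

\emph{The tree.} It contributes the cyclic sum over $1,2,3$ of $I([\phi_1,\phi_2]_\lambda,\phi_3,\phi_4)$. Applying $K$ in the last slot gives the Jacobiator of $[\,,]_\lambda$, which vanishes at $\lambda=0$. Hence $O_{-2}=0$, and $O_{-1}$ vanishes when one input is a gauge field. The rest of $O_{-1}$ vanishes by Lemma \ref{divisible}. By \eqref{symbol} and \eqref{bracket}, the term of order $\lambda^0$ is
\[
D\,(B_{12}B_{34}+B_{13}B_{24}+B_{14}B_{23})=D\pol(B^2/8),
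\]
where $B_{ij}=B(\phi_i,\phi_j)$.

\emph{The square.} Place its vertices at points $x_1,\dots,x_4$ of $\mathbb R/\mathbb Z$. The current at $x$ is
\[
y(x)=\sum_jp_j\,\psi(x-x_j),\qquad\psi(x)=\tfrac12-x\ \text{ on }(0,1).
\]
For each cyclic order, $d^3y$ is $\pm D$ times Lebesgue measure. Since $O_0$ and $D$ are both alternating, the cyclic orders add up to $D$ times an integral over the whole torus.

In order $\lambda^0$, the integrand is the trace of the ordered product of the operators $[\phi_i,-]$ on transverse plane waves. These operators are triangular with respect to vectors and gauge fields. On $\g$ the diagonal block is $v_i\cdot y+\ad a_i$. On vectors it is $v_i\cdot y-J_i$. The divergence intertwines the latter with the scalar $v_i\cdot y$, so the trace over transverse vectors is the trace over $\C^3$ minus the trace over $\C$. We obtain a nonzero constant times
\[
D\int\tr\prod_{\text{ordered}}\Big(Q_i+\sum_{j\ne i}m_{ij}\,\psi(x_i-x_j)\Big)\,dx ,
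\]
where $Q_i$ acts by $\ad a_i$, $-J_i$, $0$ on the virtual space $\g+\C^3-\C$.

Expand the product. Let $T$ be the set of indices $i$ that contribute a scalar term, and let $j(i)$ be the index chosen by $i$. If some $i\in T$ is not of the form $j(i')$, the integral over $x_i$ vanishes. So $j$ is a permutation of $T$. A cycle of length $r$ contributes the trace of the corresponding product of the $J_i$, multiplied by $\sum_{n\ne0}(2\pi in)^{-r}$. This sum is $-\frac1{12},0,\frac1{720}$ for $r=2,3,4$. The indices outside $T$ give a symmetrized trace.

The integral is therefore the polarization of the quartic part of
\[
\exp\left(-\frac{\tr J^2}{24}+\frac{\tr J^4}{2880}\right)\left(\tr e^{a}+\tr e^{-J}-1\right).
\]
On $\mathfrak{sl}_3$ we have $\tr J^4=\frac12(\tr J^2)^2$. So the first factor is $1-\frac1{24}\tr J^2+\frac1{960}(\tr J^2)^2+\cdots$, and the quartic part of the product is $\Pi$.
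\end{proof}

\begin{corollary}\label{list}
One can choose $\langle\,,\rangle$ and $\kappa$ with $O_0=0$ exactly when $\g$ is on the list of Theorem \ref{A}. In that case
\begin{equation}\label{solution}
\kappa^2=-\frac{c(N+2)}{120},\qquad\langle a,a\rangle=-\frac{10\kappa}{N+2}\tr a^2 .
\end{equation}
\end{corollary}

\begin{proof}
Neither $\tr(J_1J_2)$ nor $\pol(\tr J^2)^2$ vanishes identically on transverse plane waves with $\sum p_i=0$. For the second, take $m_{13}=m_{23}=0$ and the other entries generic, which leaves $8m_{12}m_{21}m_{34}m_{43}$. So $O_0=0$ is equivalent to $B^2=-8c\,\Pi$.

Comparing coefficients gives \eqref{solution} together with
\[
\tr a^4=\frac5{2(N+2)}(\tr a^2)^2 .
\]
This identity forces $\g$ to be simple, because its left side has no terms mixing two ideals. It holds for the eight listed algebras \cite{Ok}. For the remaining $\mathfrak{sl}_n$, $\mathfrak{so}_n$ and $\mathfrak{sp}_n$ it fails: there $\tr a^4$ contains the independent quartic trace of the defining representation, with coefficient $2n$, $n-8$ and $n+8$ respectively.
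\end{proof}

\subsection{Vanishing in higher orders.}

Let $\fL$ be the Lie algebra of pairs consisting of a polynomial divergence-free vector field and a polynomial map $\C^3\to\g$. The divergence-free vector fields with coefficients homogeneous of degree $m$ form an irreducible $\mathfrak{sl}_3$-module. It is spanned by the fields $v\,(p\cdot z)^m$ with $v\cdot p=0$. Hence an identity between constant-coefficient operators holds on $\fL$ if and only if it holds on transverse plane waves.

Let $\fL^\vee=(\Omega^1/\partial\mathcal O)\oplus(\g^*\otimes\mathcal O)$ be the coadjoint module, with polynomial coefficients. The variational derivative of $O_k$ in its last slot is a Chevalley--Eilenberg cochain $c_k\in C^3(\fL,\fL^\vee)$. It vanishes if and only if $O_k$ vanishes on $\cE$.

The next lemma is the Wess--Zumino condition. It is also a case of the quadratic relations of \cite{BGKWY,W}.

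\begin{lemma}\label{WZ}
If $O_j=0$ for all $j<k$, then $c_k$ is a cocycle.
\end{lemma}

\begin{proof}
Since $(\db+\Delta_L)^2=0$, Proposition \ref{stokes} gives
\[
\db O[L]+\{I[L],O[L]\}_L+\Delta_LO[L]=0 .
\]
Take the part of order $\lambda^k$ with five legs. Closing a loop raises the order, and attaching a vertex by an edge does not lower it. So only the tree joining $O_k$ to one cubic vertex contributes, through the undeformed bracket in \eqref{bracket}.

In the first term, $\db$ turns the edge of this tree into the difference of the kernels at times $0$ and $L$. The second term cancels the kernel at time $L$. What remains is
\[
\sum_{i<j}(-1)^{i+j}\,O_k([\phi_i,\phi_j],\dots)=0 .
\]
Its variational derivative is the cocycle condition for $c_k$.
\end{proof}

\begin{theorem}\label{allorders}
If $O_0=0$, then $O=0$.
\end{theorem}

\begin{proof}
Let $k\ge1$, and assume $O_j=0$ for $j<k$. Put
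\[
\mathfrak k=\{\xi\in\fL:\iota_\xi c_k=0\}.
\]
For $\xi\in\mathfrak k$, Cartan's formula and Lemma \ref{WZ} give $L_\xi c_k=0$. Since $\iota_{[\xi,\xi']}=[L_\xi,\iota_{\xi'}]$, the space $\mathfrak k$ is a subalgebra.

The polynomial $D^{k+1}$ is homogeneous of degree $k+1$ in $p_1$. By Lemma \ref{divisible}, $\mathfrak k$ therefore contains every field of polynomial degree at most $k$.

In particular $\mathfrak k$ contains the gauge fields of degree at most $1$. These generate $\g\otimes\mathcal O$, because $[\g,\g]=\g$. So $O_k$ vanishes whenever one input is a gauge field. If $k=1$, the last statement of Lemma \ref{divisible} finishes the step.

If $k\ge2$, then $\mathfrak k$ also contains the vector fields of degree at most $2$. We have
\[
[z_2^2\partial_1,\,z_3^m\partial_2]=-2z_2z_3^m\partial_1\ne0 .
\]
By irreducibility and induction on $m$, $\mathfrak k$ contains all divergence-free vector fields. Thus $\mathfrak k=\fL$ and $c_k=0$.
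\end{proof}

Conversely, if $O_0\ne0$, then \eqref{QME} fails in order $\lambda^0$ with four legs. This completes the proof of Theorem \ref{A}.

\section{Feynman graph integrals on Calabi--Yau threefolds.}\label{CY}

From now on $X$ and $\cG$ are as in Theorem \ref{B}, and \eqref{solution} holds. We write $F$ and $R$ for the curvatures of the Chern connections on $\cG$ and $T_X$.

\subsection{Darboux frames and the covariant interaction.}

Choose local coordinates with $\Omega=d^3z$ and a K\"ahler potential $\mathsf k$. Put $\zeta^j=\partial\mathsf k/\partial\bar z^j$. Let $e_j,\bar e_j$ be the complex vector fields dual to $d\zeta^j,d\bar z^j$. Since $F^{2,0}=0$, we can also trivialize $\cG$ so that $\nabla^{1,0}=\partial$. We call these data a \textbf{Darboux frame}.

A subscript $0$ will denote a flat operator in which $\partial/\partial z^j$ and $\partial/\partial\bar z^j$ are replaced by $e_j$ and $\bar e_j$.

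\begin{lemma}\label{frame}
In a Darboux frame, $\nabla_{e_j}$, $\db^*$ and $K$ are given by the flat formulas, and
\[
\db=\db_0+\ell,\qquad\ell(\mu,A)=\big([\beta_T,\mu],\ \beta_TA+[\beta_\g,A]\big).
\]
Here $\beta=(\beta_T,\beta_\g)$ is a divergence-free $(0,1)$-form satisfying $\db_0\beta+\frac12[\beta,\beta]=0$. The curvatures have components $F_j=e_j\beta_\g$ and $R_j=-e_jJ(\beta_T)$.
\end{lemma}

\begin{proof}
The forms $\partial\zeta^j=g_{i\bar j}dz^i$ are parallel for $\nabla^{1,0}$. Their product is $\Omega$, because $\det g=1$. Thus $e_j=g^{i\bar j}\partial_i$ is a parallel frame of volume one, and the first claim follows.

On functions, $\db=\db_0+\beta_T$ with $\beta_T=(\db\zeta^j)e_j$. The divergence of $\beta_T$ is $\db\log\det g=0$. The formula for $\db$ on vector fields follows from the one on functions. Let $\beta_\g$ be the connection form of $\cG$. Then $\db^2=0$ is the stated equation for $\beta$, and the curvatures are the $\partial$-derivatives of the connection forms.
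\end{proof}

The fields $e_j,\bar e_j$ commute and preserve $\Omega\wedge\bar\Omega$. So identities proved on $\C^3$ by integration by parts remain true in a Darboux frame.

Expand the flat interaction around $\beta$:
\begin{equation}\label{expand}
I(\beta+\phi)=I(\beta)+Z_1+Z_2+I_X .
\end{equation}
Here $Z_1$ consists of the terms $\lambda^{-2}\beta\beta\mu$ and $\lambda^{-1}\beta\beta A$, and $Z_2$ consists of the terms $\lambda^{-2}\beta\mu\mu$ and $\lambda^{-1}\beta AA$. Their Hamiltonian vector fields are $\frac12[\beta,\beta]$ and $\ell\phi$. By \eqref{symbol}, the remainder on divergence-free fields is
\begin{equation}\label{IX}
I_X=I^\nabla+\frac1\lambda\int\Omega\wedge\mu^j\left(\langle F_j,A\rangle-\frac\kappa2\tr(R_jJ)+H_j\right).
\end{equation}
In this formula $I^\nabla$ is \eqref{action} with covariant derivatives, $J=\nabla\mu$, and $H_j=\frac12B(e_j\beta,\beta)$.

Only the $(1,2)$-form $H$ depends on the frame. On $\cE$, the last term of \eqref{IX} depends only on $\partial H$. Up to sign, $\partial H$ is the global form
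\[
\tfrac12\big(\langle F,F\rangle+\kappa\tr R^2\big).
\]
By \eqref{solution} and \eqref{tadpole} this form is exact, so it is $\partial$-exact by the $\partial\db$-lemma.

\begin{definition}
The \textbf{covariant interaction} is \eqref{IX}, with $H$ replaced by a global form having the same $\partial H$.
\end{definition}

\begin{lemma}\label{tree}
In a Darboux frame, modulo constants,
\[
\db I_X+\tfrac12\{I_X,I_X\}=\tfrac12\{I,I\}(\beta+\phi).
\]
\end{lemma}

\begin{proof}
Write $\tilde I(\phi)=I(\beta+\phi)$. The functional $I$ is invariant under $\db_0$, and $\db_0\beta=-\frac12[\beta,\beta]$. Hence $\db_0\tilde I=\{Z_1,\tilde I\}$. By \eqref{expand}, modulo constants,
\[
\tfrac12\{\tilde I,\tilde I\}=\db_0Z_1+\big(\db_0Z_2+\tfrac12\{Z_2,Z_2\}\big)+\big(\db_0I_X+\{Z_2,I_X\}\big)+\tfrac12\{I_X,I_X\}.
\]
The first two terms have Hamiltonian vector fields proportional to $\db_0^2\beta$ and $(\db_0+\ell)^2\phi$. Both are zero, so these terms vanish on $\cE$. The third term is $\db I_X$.
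\end{proof}

\subsection{Two analytic lemmas.}

Convergence on K\"ahler manifolds is due to Wang and Yan \cite{WY1,WY2}, and the filtration below is a form of their Getzler rescaling. We give a direct proof of the version we need.

The metric is real-analytic \cite{DK}. In its complexification, the leaves $z=\text{const}$ and $\bar z=\text{const}$ are null and totally geodesic. So near the diagonal the squared distance has the form
\[
\varphi=(z-w)^iG_{i\bar j}(z,w)(\bar z-\bar w)^j,\qquad G(w,w)=g .
\]

\begin{lemma}\label{kernel}
Let $\chi$ be a cutoff equal to $1$ near the diagonal, and let $y=(\bar z-\bar w)/t$. For every $r$,
\[
P_t=\chi\,e^{-(z-w)\cdot Gy}\,\Phi+(\text{a remainder that is $C^r$ on }X\times X\times[0,L]).
\]
Here $\Phi$ is a polynomial in $y,dy,dt,d\bar w$, of degree bounded independently of $r$, with coefficients smooth in $(z,w,t)$. The same holds for all holomorphic covariant derivatives of $P_t$.
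\end{lemma}

\begin{proof}
Holomorphic derivatives preserve this form, so we may ignore $K$. Treat $\theta=dt/t$ as an odd parameter. We then need the heat kernel of $\Box'=\Box+\theta\db^*$. By the Bochner--Kodaira formula,
\[
\Box'=-g^{i\bar j}\nabla_i\nabla'_{\bar j}+U,\qquad\nabla'_{\bar j}=\nabla_{\bar j}+\theta\iota_{\bar j},
\]
where $U$ is an endomorphism containing at most one contraction $\iota$.

The heat kernel has an expansion $t^{-3}e^{-\varphi/t}\sum_kt^kb_k$, valid with all derivatives \cite[Chapter 2]{BGV}. Its coefficients satisfy
\begin{equation}\label{transport}
\Big(k+g^{i\bar j}\big(\varphi_{\bar j}\nabla_i+\varphi_i\nabla'_{\bar j}+\varphi_{i\bar j}\big)-3\Big)b_k=-\Box'b_{k-1}.
\end{equation}
On the diagonal, $b_0$ is a multiple of $d^3(\bar z-\bar w)$.

Put $\xi=d(\bar z-\bar w)-\theta(\bar z-\bar w)=t\,dy$. Filter Taylor series along the diagonal by giving weight $1$ to $\bar z-\bar w$ and $\xi$, weight $-1$ to $\theta$, and weight $0$ to $z-w$ and $d\bar w$. The operator $\partial_{\bar j}+\theta\iota_{\bar j}$ kills $\xi$. Hence $\nabla_i$ preserves the filtration, while $\nabla'_{\bar j}$, $U$ and $\Box'$ lower the weight by at most one.

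Since $\varphi_i$ has weight at least one, the operator on the left of \eqref{transport} preserves the filtration. It equals $k$ plus the Euler operator plus terms that raise the Taylor order. Solving order by order, we find that $b_k$ has weight at least $3-k$.

Now substitute $\bar z-\bar w=ty$, $\xi=t\,dy$ and $\theta=dt/t$. No negative power of $t$ remains in $t^{k-3}b_k$, and at most four factors $\bar z-\bar w$ need to be converted. Terms of high order in $t$ or in $z-w$, $\bar z-\bar w$ go into the remainder.
\end{proof}

\begin{lemma}\label{bounded}
Suppose that the vertices involve only holomorphic covariant derivatives. Then $w_\Gamma$ is bounded on the compactified Schwinger space by a $C^r$ norm of the test form, for some $r$. It has a limit on the interior of each face.
\end{lemma}

\begin{proof}
Insert Lemma \ref{kernel} on every edge and expand. Absorb into the test form the remainders and the self-loops, on which $y=dy=0$. The components of the remaining graph are treated in the same way, so suppose there is only one. With small cutoffs and a partition of unity, all its vertices lie in one chart, where $G$ is as close to the identity as we wish.

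By \eqref{kirchhoff}, $y$ and $\bar u$ are linear in $\eta$, with coefficients smooth in local coordinates $\tau$ on the compactified space. Only the top power of $d\eta$ contributes to the integral. So each coefficient of $w_\Gamma$ is a sum of integrals
\[
\int f(z,\tau)\,\eta^\alpha\,e^{-S}\,(\det M)^3\,d\mathrm{vol},\qquad S=\sum_e\varphi_e/t_e ,
\]
where $f$ is bounded together with sufficiently many $z$-derivatives.

Differentiating $S$ gives $\partial S/\partial u=(1+\varrho)\eta$, with $\varrho$ smooth in $(z,\tau)$. Its norm is below $\frac12$, because $C$ is bounded while $G-1$ and $u$ are small. Therefore
\[
\eta\,e^{-S}=-(1+\varrho)^{-1}\partial_ue^{-S}.
\]
Since $\partial_u\eta=0$, repeated integration by parts removes $\eta^\alpha$. What remains is bounded, because $S\ge\frac12\bar u\cdot Mu$.

Near an interior point of a face, the shrinking parameters are all comparable to a single parameter $\epsilon$. Laplace's method gives a locally uniform expansion in powers of $\epsilon^{1/2}$ with local coefficients. Boundedness excludes negative powers, so the limit exists.
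\end{proof}

\subsection{The quantum master equation.}

Choose a root of $\Gamma$ and do not integrate over it. Then $O_\Gamma$ is the integral over $X$ of a density $o_\Gamma$.

\begin{lemma}\label{compare}
Fix $x\in X$, and choose a Darboux frame centered at $x$ with $\zeta=z+O(|z|^2)$. Then $o_\Gamma(x)$ is the sum of the flat densities $o_{\Gamma'}(0)$, where $\Gamma'$ runs over all subdivisions of the edges of $\Gamma$ by bivalent vertices $Z_2$. The flat densities are evaluated on the Taylor series at $x$, in the variables $(\zeta,\bar z)$, of $\beta$ and of the inputs.
\end{lemma}

\begin{proof}
Rescale $t$ by $\epsilon$ and the coordinates by $\epsilon^{1/2}$. The integrand becomes a formal series in $\epsilon^{1/2}$ whose coefficients are polynomials times the flat Gaussian. Laplace's method integrates this series term by term.

After rescaling, the substitution $(z,\bar z)\mapsto(\zeta,\bar z)$ is the identity plus $O(\epsilon^{1/2})$. It is thus the exponential of a formal complex vector field with polynomial coefficients. Lie derivatives integrate to zero, so the substitution does not change the integrals.

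In the new variables, Lemma \ref{frame} gives $\db^*=\db_0^*$ and $\Box=\Box_0+[\ell,\db_0^*]$. The second summand has positive relative order in $\epsilon$. So the formal heat kernel is given by Duhamel's series.

Put $E_t=\exp(-t\Box_0-dt\,\db_0^*)$. Since $(\db_0^*)^2=0$, the only words that survive in Duhamel's series have the form $(\db_0^*\ell)^a(\ell\db_0^*)^b$, with heat operators between the factors. Collecting them gives, with Koszul signs,
\begin{equation}\label{duhamel}
\exp(-t\Box-dt\,\db^*)=\sum_{m\ge0}\int_{t_0+\dots+t_m=t}E_{t_0}\,\ell\,E_{t_1}\cdots\ell\,E_{t_m},
\end{equation}
where the integrals are fiber integrals of forms.

On divergence-free fields, $\ell$ is $K$ composed with the Hessian of $Z_2$. So the terms of \eqref{duhamel} are the subdivided edges. The flat forms $w_{\Gamma'}$ are smooth on their compactified Schwinger spaces, so the limit $\epsilon\to0$ commutes with the fiber integrals. Integrating over $\PP_\Gamma$ gives the claim.
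\end{proof}

\begin{theorem}\label{curved}
The integrals defining $I_X[L]$ converge absolutely on Schwinger space, and $I_X[L]$ satisfies \eqref{QME}.
\end{theorem}

\begin{proof}
Convergence follows from Lemma \ref{bounded}. By Proposition \ref{stokes}, it remains to show that the anomaly $O^X$ of $I_X$ vanishes on $\cE$. Its constant term vanishes because $O^X$ has degree one.

In any other term, the first input is either a gauge field $A$ or a field $\curl\alpha$. By a partition of unity, we may assume that $A$ or $\alpha$ is supported in a chart. Take the vertex carrying this input as the root, and integrate by parts so that $A$ or $\alpha$ is not differentiated. Then the density is the variational derivative paired with $A$ or $\alpha$.

By Lemmas \ref{compare} and \ref{current}, graphs with a bridge and more than one edge contribute zero. Now consider the bridgeless graphs with vertices from $I_X$. Their subdivisions are exactly the bridgeless flat graphs with vertices from \eqref{expand} and at least one leg $\phi$. The remaining terms are $\db I_X+\frac12\{I_X,I_X\}$, and Lemma \ref{tree} computes them.

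Altogether, the variational derivative of $O^X$ at each point equals that of the flat functional $O(\beta+\phi)$. Both $\beta$ and $\phi$ are divergence-free, so it vanishes by Theorem \ref{allorders}.
\end{proof}

\begin{example}
Let $X$ be the product of a K3 surface and an elliptic curve, where the K3 surface carries a line bundle of self-intersection $-10$. Embed its structure group in $E_8$ by a coroot. Then $\ch_2(\ad\cG)=-600$ and $\ch_2(T_X)=-24$, in units of the point class of the K3 surface. So \eqref{tadpole} holds.
\end{example}

\subsection{Independence of the metrics.}

The vacuum graphs have no leg to serve as a root, so they need one more lemma.

The graded dual $\mathsf F$ of $\fL$ is the space of linear differential expressions in a divergence-free field. It is a module over $\C[p]$, where $p$ acts by differentiation. Let $\mathfrak a\subset\fL$ consist of the affine vector fields and the constant gauge fields, and let $\mathsf M=\mathfrak a^\perp\subset\mathsf F$. By Lemma \ref{frame}, the elements of $\mathsf M$ evaluated on $\beta$ are the components of $F$, $R$ and their holomorphic covariant derivatives.

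\begin{lemma}\label{poincare}
Suppose that a density $\delta\in\mathsf M^{\otimes4}$ has zero variational derivative. Then $\delta=\sum_j\partial_j\gamma^j$ with $\gamma^j\in\mathsf M^{\otimes4}$.
\end{lemma}

\begin{proof}
The modules $\mathsf M$ and $\mathsf F$ are finitely generated, torsion-free, and locally free away from the origin. Let $\mathsf N$ be a tensor product over $\C$ of three of them. We claim that the three components of $p_1+p_2+p_3$ form a regular sequence on $\mathsf N$.

By \cite[Proposition 1.2.10]{BH}, it suffices to show that $\mathsf N$ has depth at least three at each prime containing these components. At the origin this holds because each factor has depth at least one. At any other prime, one factor is locally free, and its momentum can be replaced by $p_1+p_2+p_3$ as a coordinate. This proves the claim.

So the Koszul complex of $\mathsf N$ for the total derivative has no higher homology. This has two consequences. First, a variational derivative with zero curl is a gradient. Hence $\delta$ is a total derivative in $\mathsf F^{\otimes4}$.

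Second, $\mathsf F/\mathsf M$ has finite length, so $\mathsf N\otimes(\mathsf F/\mathsf M)$ has no higher Koszul homology either. Thus $\mathsf N\otimes\mathsf M\to\mathsf N\otimes\mathsf F$ is injective modulo total derivatives. Applying this to each of the four factors in turn proves the lemma.
\end{proof}

\begin{theorem}\label{invariance}
Any two choices of Ricci-flat metric and Hermitian structure are joined by a family $I_X[L]$ over $\Omega^*([0,1])$ that satisfies \eqref{QME} with $\db+d_s$ in place of $\db$, up to field-independent terms of order $\lambda^k$ with $k\le0$.

If $H^*(X,\ad\cG)=0$, then $\lim_{L\to\infty}I_X[L](0)=\sum_k\lambda^kF_k$ exists, and $F_k$ is independent of both choices for $k\ge1$.
\end{theorem}

\begin{proof}
By Yau's theorem \cite{Y} and the implicit function theorem, the two choices are joined by a smooth path with parameter $s$, along which $\det g_s=1$. Replace $\db$ by $\db+d_s$ everywhere, including in $\Box$. We check that the previous arguments still apply.

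In Lemma \ref{frame}, $\beta$ acquires a $ds$-component. It is divergence-free because $d_s\log\det g_s=0$. The $ds$-component of $\partial H$ is $\partial$-exact: it is proportional to $\partial$ of the Bott--Chern form that pairs the logarithmic derivatives of the two metrics with $F$ and $R$. In Lemma \ref{kernel}, the operators $\nabla'_{\bar j}$ and $U$ acquire terms containing $ds$ and one contraction, and these lower the weight by at most one. The other proofs are unchanged. So every term of the anomaly that has a leg vanishes.

Now consider the constant term of order $\lambda^k$, where $k\ge1$. Average over the choice of root. By Lemma \ref{compare}, the density is $\delta(\beta,\beta,\beta,\beta)$ for a universal expression $\delta\in\mathsf F^{\otimes4}$ that is invariant under $SL_3$ and $\g$.

Modulo total derivatives, $\delta$ is the flat anomaly $O_k/4!$. Indeed, the only flat graphs missing from Lemma \ref{compare} are the trees and the square made of four vertices $Z_2$, and these have order at most zero. So $\delta$ has zero variational derivative.

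We claim that $\delta\in\mathsf M^{\otimes4}$. The vertices of $I_X$ in a bridgeless graph depend on $\beta$ only through $F$ and $R$. It remains to examine an insertion of $\vartheta\xi$ on the edges, where $\xi\in\mathfrak a$ and $\vartheta$ is an odd constant. By \eqref{duhamel}, inserting it in all possible ways amounts to adding $[\vartheta\ell_\xi,\db_0^*]$ to $\Box_0$.

This commutator vanishes if $\xi$ is constant. If $\xi$ is linear, it replaces every $dy_e$ by $dy_e+\vartheta\xi^{T}y_e$. By \eqref{kirchhoff}, this is the substitution $d\eta\mapsto d\eta+\vartheta\xi^T\eta$. It does not change the coefficient of the top power of $d\eta$, which is what Lemma \ref{current} extracts. The claim follows.

By Lemma \ref{poincare}, $\delta=\sum_j\partial_j\gamma^j$ with $\gamma^j\in\mathsf M^{\otimes4}$. The symmetry group is reductive, so we can choose $\gamma$ equivariant. Then $\gamma(\beta)$ is a global tensor built from $F$, $R$ and their covariant derivatives. Its divergence integrates to zero over $X$. This proves the first statement.

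Finally, $K$ kills harmonic forms in the $\mu$-sector. If $H^*(X,\ad\cG)=0$, there are no harmonic forms in the gauge sector. So $P_t$ decays exponentially with all derivatives as $t\to\infty$. By Lemma \ref{bounded}, the limit $L\to\infty$ exists, and the bracket and Laplacian terms of \eqref{QME} tend to zero. The constant term of the family equation becomes $d_sF_k=0$ for $k\ge1$.
\end{proof}

\begin{remark}
The hypotheses of Theorem \ref{C} hold, for example, on an abelian threefold with a flat $PGL_2$-bundle whose holonomy is the Klein four-group. In that case $\ad\cG$ is a sum of three nontrivial flat line bundles. We have not computed the $F_k$ in any example. We make no claim about $F_0$, which should be combined with an analytic torsion.
\end{remark}

\end{document}
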